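\documentclass[reqno,11pt]{article}

\usepackage{a4wide}
\usepackage[pdfborder={0 0 0}]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\loc}{{\rm loc}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\newcommand{\Ric}{{\bf Ric}}
\newcommand{\mgw}{\mu^{\rm wave}}
\newcommand{\mmat}{\mu^{\rm mat}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Distributional curvature of Lorentzian metrics\\ and Burnett's conjecture}
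\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Burnett's conjecture: if solutions of the Einstein vacuum equations converge locally uniformly and their first derivatives stay locally bounded, then the limit solves the Einstein--massless Vlasov system. We assume no symmetry, no gauge condition, no rate of convergence and no bound on second derivatives.

The curvature is used only as a distribution. As a result, bounds in $W^{1,3}\cap C^{0,\sigma}$ suffice, the limit need not be smooth, and the approximating metrics may themselves carry massless Vlasov matter.

\bigskip

\centerline{\bf R\'esum\'e}

\medskip

Nous d\'emontrons la conjecture de Burnett~: si des solutions des \'equations d'Einstein dans le vide convergent localement uniform\'ement et si leurs d\'eriv\'ees premi\`eres restent localement born\'ees, alors la limite est solution du syst\`eme d'Einstein--Vlasov sans masse. Nous ne supposons ni sym\'etrie, ni condition de jauge, ni vitesse de convergence, ni borne sur les d\'eriv\'ees secondes.

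La courbure n'intervient qu'au sens des distributions. Des bornes dans $W^{1,3}\cap C^{0,\sigma}$ suffisent donc, la limite peut \^etre non lisse, et les m\'etriques de la suite peuvent elles-m\^emes porter de la mati\`ere de Vlasov sans masse.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Gigli} Gigli defined the curvature tensor of an ${\sf RCD}$ space by moving one derivative onto test objects which are bounded and have a single weak derivative. These objects are stable under products, and the identities of the smooth calculus survive. In this paper a similar weak form of the curvature appears in a problem in general relativity where only first derivatives of the metric are under control.

Let $g_n$ be Lorentzian metrics with ${\rm Ric}(g_n)=0$ which converge uniformly to a metric $g$, while their first derivatives converge only weakly. The Ricci tensor is quadratic in these derivatives, so $g$ need not be Ricci flat. The oscillations leave behind an effective matter field, first computed by Isaacson \cite{Isaacson} and Choquet-Bruhat \cite{CB}. Burnett \cite{Burnett} proposed that this matter always consists of massless particles which do not collide. In other words, there should be a nonnegative measure $\mu$ on the null directions of $g$ such that
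\begin{equation}
\label{eq:EV}
{\rm Ric}(g)=\int\xi\otimes\xi\,\d\mu,\qquad\text{$\mu$ is transported by the null geodesic flow of $g$.}
\end{equation}
This is the Einstein--massless Vlasov system; its precise meaning is given in Definition \ref{def:sol}.

\begin{conjecture}[Burnett]
\label{conj}
Let $g_n$ be smooth Ricci flat Lorentzian metrics converging locally uniformly to a smooth Lorentzian metric $g$, with locally uniformly bounded first derivatives. Then there is $\mu$ such that \eqref{eq:EV} holds.
\end{conjecture}

Green and Wald \cite{GW} showed that the effective stress-energy tensor is traceless and satisfies the weak energy condition. The harder part of the conjecture is the transport equation. Huneau and Luk proved it under $\mathbb U(1)$ symmetry in an elliptic gauge \cite{HL1}, and Guerra and Teixeira da Costa \cite{GT} gave a simpler and more general proof in the same symmetry class. Luk and Rodnianski \cite{LR} treated spacetimes which are regular in the angular directions of a double null foliation. To our knowledge, the best result without symmetry or angular regularity is due to Huneau and Luk \cite{HL2}. They assume that the metrics are given in generalized wave coordinates and oscillate at a single scale, meaning that $|\p^k(g_n-g)|\leq C\lambda_n^{1-k}$ for $k=0,1,2$ and some $\lambda_n\to0$. We refer to \cite{HL3} for a survey.

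We remove both assumptions, and show that the Einstein--massless Vlasov system is itself closed under such limits.

\begin{theorem}
\label{thm:main}
Let $M$ be a smooth manifold of dimension $d\geq3$, and let $(g_n,\mu_n)$ be weak solutions of the Einstein--massless Vlasov system on $M$. Assume that:
\begin{itemize}
\item[i)] $g_n$ converges locally uniformly to a Lorentzian metric $g$;
\item[ii)] $(g_n)$ is bounded in $W^{1,3}_\loc\cap C^{0,\sigma}_\loc$ for some $\sigma\in(0,1)$;
\item[iii)] the densities of the $\mu_n$ are bounded in $L^{3/2}_\loc$.
\end{itemize}
Then there is $\mu$ such that $(g,\mu)$ is a weak solution. In particular, taking $\mu_n=0$, Conjecture \ref{conj} is true.
\end{theorem}

The proof has three steps. In Section \ref{se:curv} we use that the weak curvature is invariant under changes of chart with only two weak derivatives. We choose charts by an elliptic condition, and the Einstein equations then force these charts to be generalized wave coordinates. Elliptic equations for an auxiliary Euclidean metric were used before by Reintjes and Temple \cite{RT} to improve Lorentzian charts. For Sobolev metrics on a manifold, distributional curvature itself goes back to Geroch and Traschen \cite{GeT}; see also \cite{LM}.

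In Section \ref{se:waves} we show that three waves can interact in the limit only through parallel frequencies. The role of such trilinear cancellations was discovered in \cite{HL1,HL2}. Our argument uses one of the waves as a test function in the energy identity for the other two. It decomposes the directions of the frequencies but never their size, and this is why no scale $\lambda_n$ is needed.

In Section \ref{se:proof} we derive \eqref{eq:EV}. As in \cite{HL1}, the new matter is a microlocal defect measure in the sense of Tartar \cite{Tartar} and G\'erard \cite{Gerard}. Its transport is obtained from an energy identity, as was done in \cite{FM} for the linear wave equation.

\section{Curvature of Lorentzian metrics with one derivative}
\label{se:curv}

We call a function or a tensor field \emph{admissible} if it is continuous and belongs to $W^{1,3}_\loc$. All metrics are Lorentzian and admissible. Indices run from $0$ to $d-1$, and $\eta={\rm diag}(\epsilon_0,\ldots,\epsilon_{d-1})={\rm diag}(-1,1,\ldots,1)$. We write $\la\cdot,\cdot\ra$ for the product given by $g$ and $|\cdot|$ for the Euclidean norm. In a chart we put
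\[
\rho:=\sqrt{|\det g|},\qquad G^{\alpha\beta}:=\rho g^{\alpha\beta},\qquad Pu:=\p_\alpha(G^{\alpha\beta}\p_\beta u),\qquad H^i:=\rho^{-1}\p_\alpha G^{\alpha i},
\]
so that $P=\rho\Box_g$ and $H^i=\Box_gx^i$. The same objects for $g_n$ carry a subscript $n$.

Here is the traced counterpart of the tensor introduced in \cite{Gigli}.

\begin{definition}[Distributional Ricci tensor]
For admissible vector fields $X,Y$, one of which has compact support, we set
\[
\Ric(X,Y):=\int\div X\,\div Y-\tr(\nabla X\circ\nabla Y)\,\d{\rm vol}_g.
\]
\end{definition}

For smooth objects this equals $\int{\rm Ric}(X,Y)\,\d{\rm vol}_g$, and it is continuous when $g,X,Y$ converge strongly in $C^0\cap W^{1,3}$. By approximation, $\Ric(fX,Y)=\Ric(X,fY)$ for admissible $f$. In the same way, Bochner's formula for the coordinate functions gives
\begin{equation}
\label{eq:bochner}
Pg^{ij}=G^{i\lambda}\p_\lambda H^j+G^{j\lambda}\p_\lambda H^i+2\rho\la\Gamma^i,\Gamma^j\ra+2T^{ij}.
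\end{equation}
Here $\Gamma^i=(\Gamma^i_{\alpha\beta})$ are the Christoffel symbols, $G\,\p H$ means $\p(GH)-H\,\p G$, and $T^{ij}$ is the distribution $f\mapsto\Ric(f\nabla x^i,\nabla x^j)$.

\bigskip

A function $s$ on $T^*M\setminus0$ will be called \emph{$r$-homogeneous} if $s(x,t\xi)=t^rs(x,\xi)$ for every real $t\neq0$, negative values included. A \emph{kinetic measure} is a positive linear functional on the continuous $2$-homogeneous functions with compact support in $x$. Let $\PP$ be the projective space of covectors of $\R^d$. In a chart, restriction to $|\xi|=1$ identifies a kinetic measure with a Radon measure in the variables $(x,\xi)\in\R^d\times\PP$. Its marginal in $x$ is called its \emph{density}. We put $p(x,\xi):=\la\xi,\xi\ra$ and $\{p,a\}:=\p_\xi p\cdot\p_xa-\p_xp\cdot\p_\xi a$.

\begin{definition}[Weak solutions]
\label{def:sol}
A weak solution of the Einstein--massless Vlasov system consists of a metric $g$ and a kinetic measure $\mu$, concentrated on $\{p=0\}$ and with density in $L^{3/2}_\loc$, such that
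\begin{subequations}
\begin{align}
\label{eq:einstein}
\Ric(X,Y)&=\mu\big(\xi(X)\xi(Y)\big),\\
\label{eq:vlasov}
\mu\big(\{p,a\}\big)&=0
\end{align}
\end{subequations}
for all $X,Y$ as above and all smooth $1$-homogeneous $a$ with compact support in $x$.
\end{definition}

For smooth $g$, the even lift of $\mu$ to the cosphere bundle is a radially averaged measure solution in the sense of \cite{HL1}. In general \eqref{eq:vlasov} makes sense because $\p g\in L^3_\loc$. By approximation it remains true when $a$ is a smooth function of $(x,\xi)$ and of finitely many admissible functions of $x$. The chain rule then shows that Definition \ref{def:sol} is invariant under diffeomorphisms of class $C^1\cap W^{2,3}_\loc$.

\bigskip

For $b\in C^\infty(\PP)$ we denote by the capital letter $B=b(D)$ the corresponding Fourier multiplier on $\R^d$. It is real and symmetric. The multiplier with symbol $\xi_\alpha\xi_\beta/|\xi|^2$ is called $R_{\alpha\beta}$. We shall use three classical facts.
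\begin{itemize}
\item[(A)] For $1<r<\infty$, $B$ is bounded on $L^r$ with norm at most $C_r\|b\|_{C^d}$. It is also bounded on $L^3\cap C^{0,\sigma}$ (see \cite{Stein}).
\item[(B)] For $\chi\in C_c(\R^d)$ and $1<r<\infty$, the commutator $[B,\chi]$ is compact on $L^r$ (see \cite{Uchiyama}).
\item[(C)] Let the subscript $\varepsilon$ denote mollification. If $f\in W^{1,3}_\loc$ and $u\in L^3_\loc$, then $\p\big((fu)_\varepsilon-fu_\varepsilon\big)\to0$ in $L^{3/2}_\loc$ (see \cite[Lemma II.1]{DL}).
\end{itemize}

\begin{proposition}[Choice of charts]
\label{prop:gauge}
Assume the hypotheses of Theorem \ref{thm:main} and decrease $\sigma$ slightly. Around every point of $M$ there are charts $y$ and $y_n$, for $n$ large, bounded in $W^{2,3}$ and with $y_n\to y$ in $C^1$, such that the following holds on a ball $U$ around the image of the point.

The components of $g_n$ in the chart $y_n$ are bounded in $W^{1,3}\cap C^{0,\sigma}$, are uniformly close to $\eta$, and converge uniformly to those of $g$ in the chart $y$. Moreover
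\begin{equation}
\label{eq:gauge}
H^i_n\ \text{ is bounded in }W^{1,3/2}_\loc(U),\qquad P_ng_n^{ij}\ \text{ is bounded in }L^{3/2}_\loc(U).
\end{equation}
\end{proposition}

\begin{proof}
Start from a smooth chart centered at the point, with $g(0)=\eta$. Put $k_n:=\chi(\cdot/r)(g_n^{-1}-\eta)$, where $\chi$ is a cutoff equal to $1$ near $0$. Since $\sigma$ was decreased, $k_n$ converges in the algebra $\mathcal B:=L^3\cap C^{0,\sigma}(\R^d)$. Given $\varepsilon_0>0$, we have $\|k_n\|_{\mathcal B}\leq\varepsilon_0$ if $r$ is small and $n$ is large.

For $k$ equal to $k_n$ or to its limit, we look for $y=x+v(x)$ such that the push-forward $\tilde g^{ij}$ of $\eta+k$ satisfies
\begin{equation}
\label{eq:elliptic}
\sum_i\epsilon_i\frac{\p\tilde g^{ij}}{\p y^i}=0\qquad\forall j.
\end{equation}
Let $V:=\d v$. By the Piola transformation, \eqref{eq:elliptic} says that the columns of
\[
{\rm adj}(I+V)\,\eta\,\big((I+V)(\eta+k)(I+V)^T-\eta\big)=\eta(V\eta+\eta V^T)+\eta k+N(V,k)
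\]
are divergence free in $x$. Here $N$ is a polynomial without constant or linear terms. The divergence of the first term on the right is
\[
(Lv)^j:=\Delta v^j+\epsilon_j\p_j\sum_i\epsilon_i\p_iv^i.
\]
The symbol of $-L$ is the positive definite matrix $|\xi|^2I+\eta\xi\otimes\eta\xi$. It is therefore enough to solve
\[
V=\mathcal T\big(\eta k+N(V,k)\big),\qquad\mathcal T:=-\d L^{-1}\div.
\]
The operator $\mathcal T$ is a matrix of multipliers as in (A), and its range consists of gradients. For $\varepsilon_0$ small the right hand side is a contraction on a ball of radius $C\varepsilon_0$ in $\mathcal B$, and the fixed point depends continuously on $k$. The iterates starting from $0$ satisfy
\[
\|\p V_{l+1}\|_{L^3}\leq C\|\p k\|_{L^3}+C\varepsilon_0\|\p V_l\|_{L^3},
\]
so that $\|\p V\|_{L^3}\leq C\|\p k\|_{L^3}$. Normalizing $v(0)=0$, we obtain diffeomorphisms $y_n,y$ of $\R^d$ with all the stated properties except \eqref{eq:gauge}.

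We now work in the new chart and drop $n$ and the tilde. By \eqref{eq:elliptic}, the $L^3$ vector field $(\epsilon_i\p_\beta g^{ij})_i$ is divergence free, whence
\[
\sum_i\epsilon_i\p_iPg^{ij}=\p_\alpha\Big(\sum_i\epsilon_i\,\p_iG^{\alpha\beta}\,\p_\beta g^{ij}\Big).
\]
By \eqref{eq:einstein} and (iii), $T^{ij}$ is bounded in $L^{3/2}$. Applying $\sum_i\epsilon_i\p_i$ to \eqref{eq:bochner} we thus get
\[
\sum_i\epsilon_i\p_i\big(G^{i\lambda}\p_\lambda H^j+G^{j\lambda}\p_\lambda H^i\big)=\p_\alpha F^{\alpha j},
\]
with $F$ bounded in $L^{3/2}$ and $H$ bounded in $L^3$. By (C), the mollifications of $H$ solve systems of the same form, with the same bounds as $\varepsilon\to0$. The coefficients are uniformly close to those of $L$. The interior Calder\'on--Zygmund estimate then gives the first bound in \eqref{eq:gauge}, and the second follows from \eqref{eq:bochner}.
\end{proof}

\section{Products of waves on rough backgrounds}
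\label{se:waves}

This section does not use the Einstein equations. We fix metrics $g_n$ on $\R^d$ which equal $\eta$ outside a fixed compact set, are bounded in $W^{1,3}_\loc$, and converge uniformly to a metric $g$.

\begin{definition}[Waves]
A wave is a sequence of functions $\phi_n$, bounded in $W^{1,3}\cap C^{0,\sigma}(\R^d)$ and locally uniformly convergent, such that $P_n\phi_n$ is bounded in $L^{3/2}(\R^d)$.
\end{definition}

We denote the limit by $\phi$, and note that $P_n\phi_n\rightharpoonup P\phi$ in $L^{3/2}$. For any convergent sequence, a prime denotes the difference from the limit, with $n$ omitted. Thus $\phi':=\phi_n-\phi$ and $G':=G_n-G$.

We first check that multipliers preserve waves. Any $m\in C^\infty(\PP^3)$ has a rapidly convergent expansion $\sum b_1\otimes b_2\otimes b_3$ in spherical harmonics, and we put
\[
m[u,v,w]:=\sum B_1u\,B_2v\,B_3w.
\]
By (A), there is $l=l(d)$ such that this map is bounded from $(L^3)^3$ to $L^1$, with norm at most $C\|m\|_{C^l}$. For $m\in C^\infty(\PP^2)$ we define $m[u,v]$ in the same way. The next lemma is a case of Calder\'on's commutator theorem \cite{Calderon} in which parity yields an exact formula.

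\begin{lemma}
\label{le:comm}
Given $b\in C^\infty(\PP)$, there are $c^\lambda_\alpha\in C^\infty(\PP^2)$ such that
\begin{equation}
\label{eq:c}
\xi_\lambda c^\lambda_\alpha(\xi,\zeta)=\xi_\alpha b(\xi),\qquad\zeta_\lambda c^\lambda_\alpha(\xi,\zeta)=\zeta_\alpha b(\zeta),\qquad c^\lambda_\alpha(\xi,\xi)=\p_{\xi_\lambda}(\xi_\alpha b).
\end{equation}
If $u\in W^{1,3}$ and $Pu\in L^{3/2}$, then $PBu\in L^{3/2}$, and for all $w\in L^3$
\begin{equation}
\label{eq:comm}
\int w\,(PBu-BPu)=\int w\,\p_\alpha G^{\alpha\beta}\,B\p_\beta u-\p_\lambda G^{\alpha\beta}\,c^\lambda_\alpha[w,\p_\beta u].
\end{equation}
The same holds for $g_n$. In particular, if $(\phi_n)$ is a wave, so is $(B\phi_n)$.
\end{lemma}

\begin{proof}
Fix $\alpha$ and put $a(\xi):=\xi_\alpha b(\xi)$. Since $a$ is $1$-homogeneous, the conditions $c\cdot\xi=a(\xi)$ and $c\cdot\zeta=a(\zeta)$ depend only on a point of $\PP^2$. They are affine in $c$, so by a partition of unity it suffices to solve them locally. Off the diagonal, $\xi$ and $\zeta$ are linearly independent and this is clear. Near the diagonal, normalize $e\cdot\xi=e\cdot\zeta=1$ for a fixed vector $e$, and take
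\[
c:=c_0+\big(a(\xi)-c_0\cdot\xi\big)e,\qquad c_0:=\int_0^1\nabla a\big(t\xi+(1-t)\zeta\big)\,\d t.
\]
We obtain $a(\xi)-a(\zeta)=c(\xi,\zeta)\cdot(\xi-\zeta)$ for all $\xi,\zeta\neq0$, which implies the last identity in \eqref{eq:c}. By the Fourier transform it also implies
\[
\int w\,[\p_\alpha B,f]v=\int\p_\lambda f\,c^\lambda_\alpha[w,v]
\]
for Schwartz functions $f,v,w$. Take $f=G^{\alpha\beta}-\eta^{\alpha\beta}$ and $v=\p_\beta u$, and conclude by density.
\end{proof}

\begin{lemma}
\label{le:strong}
Let $Z_n$ be bounded in $W^{1,3/2}_\loc\cap L^3_\loc$ on an open set. Suppose that $Z_n=\div K_n+E_n$, with $K_n\to0$ locally uniformly and $E_n\to0$ in $L^3_\loc$. Then $Z_n\to0$ in $L^3_\loc$. Consequently, every wave satisfies
\begin{equation}
\label{eq:null}
g^{\alpha\beta}R_{\alpha\beta}\p_\gamma\phi'\to0\qquad\text{in }L^3_\loc.
\end{equation}
\end{lemma}

\begin{proof}
For a cutoff $\chi$, the functions $\chi|Z_n|Z_n$ are bounded in $W^{1,1}\cap L^{3/2}$. Hence
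\[
\int\chi|Z_n|^3=\int-K_n\cdot\p(\chi|Z_n|Z_n)+E_n\,\chi|Z_n|Z_n\to0.
\]
For the second claim take $Z_n:=R_{\alpha\gamma}(G_n^{\alpha\beta}\p_\beta\phi_n-G^{\alpha\beta}\p_\beta\phi)$. Then $\p_\lambda Z_n=R_{\lambda\gamma}(P_n\phi_n-P\phi)$ is bounded in $L^{3/2}$. By (B), up to errors which tend to $0$ in $L^3_\loc$, $Z_n$ equals $G^{\alpha\beta}R_{\alpha\gamma}\p_\beta\phi'$. Since $R_{\alpha\gamma}\phi'\to0$ locally uniformly, up to such errors it also equals $\p_\beta(G^{\alpha\beta}R_{\alpha\gamma}\phi')$. So the first claim applies, and we conclude because $R_{\alpha\gamma}\p_\beta=R_{\alpha\beta}\p_\gamma$.
\end{proof}

Products of two factors are described by the following result of \cite{Tartar,Gerard}. Let $(\phi^I_n)$ be finitely many weakly convergent sequences in $W^{1,3}$. Along a subsequence there is a symmetric positive semidefinite matrix $\nu=(\nu^{IJ})$ of Radon measures on $\R^d\times\PP$, the \emph{defect measure}, such that
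\begin{equation}
\label{eq:defect}
\lim_n\int\chi\,B_1\p_\alpha\phi'^I\,B_2\p_\beta\phi'^J=\nu^{IJ}(\chi b_1b_2\,\xi_\alpha\xi_\beta)\qquad\forall\chi\in C_c(\R^d),\ b_1,b_2\in C^\infty(\PP).
\end{equation}
By (B) it depends locally on the sequences. The density of $\tr\nu$ is the weak limit of $\sum_I|\p\phi'^I|^2$, which lies in $L^{3/2}$. Hence \eqref{eq:defect} extends to all compactly supported $\chi\in L^3$.

Write $\nu=N\tr\nu$, and call \emph{polarizations} the vectors $z$ in the range of the matrix $N(x,\xi)$. This matrix is a sum of terms $z\otimes z$, so identities and inequalities between quadratic forms can be checked on polarizations. If $A^\alpha_I$ are continuous and $A^\alpha_I\p_\alpha\phi'^I\to0$ in $L^2_\loc$, then squaring and using \eqref{eq:defect} gives $A^\alpha_I\xi_\alpha z^I=0$ almost everywhere. Similarly, \eqref{eq:null} shows that the defect measure of waves is concentrated on $\{p=0\}$.

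\bigskip

We pass to products of three factors. A sequence bounded in $L^1_\loc$ is called \emph{negligible} if its integral against every $\chi\in C_c$ tends to $0$. For $u,w\in W^{1,3}$ with $Pu,Pw\in L^{3/2}$, and for admissible $\theta$ with compact support, we have the energy identity
\begin{equation}
\label{eq:energy}
\begin{split}
\int-\p_\alpha\theta\,G^{\alpha\beta}(\p_\beta u\,\p_\gamma w+\p_\beta w\,\p_\gamma u)&+\p_\gamma(\theta G^{\alpha\beta})\,\p_\alpha u\,\p_\beta w\\
&=\int\theta\,(Pu\,\p_\gamma w+Pw\,\p_\gamma u).
\end{split}
\end{equation}
For smooth $u,w$ this is an integration by parts. The general case follows because $Pu_\varepsilon\to Pu$ in $L^{3/2}_\loc$ by (C). The same identity holds for $g_n$.

\begin{lemma}
\label{le:Q0}
If $\phi,\psi,\omega$ are waves, then $\la\p\phi',\p\psi'\ra\,\p_\gamma\omega'$ is negligible.
\end{lemma}

\begin{proof}
Use \eqref{eq:energy} for $g_n$ with $u=\phi_n$, $w=\omega_n$ and $\theta=\chi\psi'$, where $\chi\in C_c^\infty$. Every term in which $\psi'$ is not differentiated tends to $0$. Therefore
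\[
\la\p\psi',\p\phi_n\ra\p_\gamma\omega_n+\la\p\psi',\p\omega_n\ra\p_\gamma\phi_n-\la\p\phi_n,\p\omega_n\ra\p_\gamma\psi'
\]
is negligible. Expand $\phi_n=\phi+\phi'$ and $\omega_n=\omega+\omega'$. The terms containing $\phi$ and $\omega$ are negligible by weak convergence. Those containing $\phi$ and $\omega'$ are computed by \eqref{eq:defect}, with the symbol
\[
\la\xi,\p\phi\ra\xi_\gamma+\la\xi,\xi\ra\p_\gamma\phi-\la\p\phi,\xi\ra\xi_\gamma,
\]
which vanishes on $\{p=0\}$. The same goes for those containing $\phi'$ and $\omega$. Thus
\[
\la\p\psi',\p\phi'\ra\p_\gamma\omega'+\la\p\psi',\p\omega'\ra\p_\gamma\phi'-\la\p\phi',\p\omega'\ra\p_\gamma\psi'
\]
is negligible. Exchange $\phi$ and $\psi$, and add the two expressions.
\end{proof}

Two orthogonal null covectors are parallel, so Lemma \ref{le:Q0} will confine the interactions to the diagonal of $\PP^3$. The next estimate controls a neighborhood of the diagonal. For $m=\sum b_1\otimes b_2\in C^\infty(\PP^2)$ we write $m(\zeta,D)u:=\sum b_1(\zeta)B_2u$.

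\begin{lemma}
\label{le:sector}
For $\delta\in(0,1)$ there are $e_\delta\in C^\infty(\PP^3)$ and $f_\delta\in C^\infty(\PP^2)$, equal to $1$ near the respective diagonals, with the following property. For every smooth $m$ vanishing on the diagonal of $\PP^3$, respectively of $\PP^2$,
\begin{align*}
\big\|(me_\delta)[u,v,w]\big\|_{L^1}&\leq C_m\delta^{1/2}\|u\|_{L^3}\|v\|_{L^3}\|w\|_{L^3},\\
\Big\|\sup_{\zeta}\big|(mf_\delta)(\zeta,D)u\big|\Big\|_{L^3}&\leq C_m\delta^{1/2}\|u\|_{L^3}.
\end{align*}
\end{lemma}

\begin{proof}
We may take $\delta$ small. Let $(b_j)$ be a partition of unity on $\PP$ made of $O(\delta^{1-d})$ bump functions of width $\delta$ with bounded overlap. Choose similar bumps $\tilde b_j$ equal to $1$ near the support of $b_j$, and $\hat b_j$ equal to $1$ on the support of $\tilde b_j$. Put
\[
e_\delta:=\sum_jb_j\otimes\tilde b_j\otimes\tilde b_j,\qquad f_\delta:=\sum_jb_j\otimes\tilde b_j.
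\]
For each $j$, a linear change of variables dilates the support of $\hat b_j$ to unit size. Such a change does not affect the norms of multipliers on $L^r$, nor those of trilinear multipliers from $(L^3)^3$ to $L^1$. After it, all derivatives of $\hat b_j$ are $O(1)$. Since $m$ vanishes on the diagonal, all derivatives of the $j$-th summand of $me_\delta$ or $mf_\delta$ are $O(\delta)$. By (A) and the expansion in spherical harmonics, the left hand sides in the statement are at most
\[
C_m\delta\sum_j\|\hat B_ju\|_{L^3}\|\hat B_jv\|_{L^3}\|\hat B_jw\|_{L^3}\qquad\text{and}\qquad C_m\delta\Big(\sum_j\|\hat B_ju\|_{L^3}^3\Big)^{1/3}
\]
respectively. For the second bound we used that only $O(1)$ summands are nonzero at a given $\zeta$.

The map $u\mapsto(\hat B_ju)_j$ has norm $O(1)$ from $L^2$ to $\ell^2(L^2)$, by Plancherel's theorem. For $r=6d$ each $\hat B_j$ has norm $O(1)$ on $L^r$, so the map has norm $O(\delta^{-1/6})$ from $L^r$ to $\ell^r(L^r)$. By interpolation $\sum_j\|\hat B_ju\|^3_{L^3}\leq C\delta^{-1/2}\|u\|^3_{L^3}$, and H\"older's inequality concludes the proof.
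\end{proof}

\begin{proposition}[Three waves]
\label{prop:three}
If $\phi,\psi,\omega$ are waves, then up to negligible sequences $\p_\alpha\phi'\,\p_\beta\psi'\,\p_\gamma\omega'$ is symmetric in $\alpha,\beta,\gamma$.
\end{proposition}

\begin{proof}
Consider symbols $s(x,\xi^1,\xi^2,\xi^3)$ which are $1$-homogeneous in each $\xi^l$ and which, as functions of $x$, are continuous and compactly supported with values in $C^\infty$. Any such $s$ can be written as $m^{\alpha\beta\gamma}\xi^1_\alpha\xi^2_\beta\xi^3_\gamma$, for instance with
\begin{equation}
\label{eq:m}
m^{\alpha\beta\gamma}:=s\,\frac{\xi^1_\alpha\xi^2_\beta\xi^3_\gamma}{|\xi^1|^2|\xi^2|^2|\xi^3|^2}.
\end{equation}
Put $\tau_n(s):=\int m^{\alpha\beta\gamma}[\p_\alpha\phi',\p_\beta\psi',\p_\gamma\omega']$, where the coefficients of the expansion of $m^{\alpha\beta\gamma}$ now depend on $x$. The Fourier representation shows that $\tau_n(s)$ depends only on $s$. Moreover $|\tau_n(s)|\leq C\sup_x\|s\|_{C^l}$ uniformly in $n$, the norm being taken on the unit spheres. So limits can be computed term by term in the expansion.

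By Lemma \ref{le:comm}, we can apply \eqref{eq:null} and Lemma \ref{le:Q0} to the waves $B_1\phi$, $B_2\psi$, $B_3\omega$. It follows that $\tau_n(s)\to0$ whenever $s$ is a smooth multiple of some $\la\xi^k,\xi^l\ra$, where $k=l$ is allowed. Since $g$ is Lorentzian, the function
\[
\Sigma:=\sum_{k\leq l}\frac{\la\xi^k,\xi^l\ra^2}{|\xi^k|^2|\xi^l|^2}
\]
is positive off the diagonal of $\PP^3$. Writing $s=\Sigma\cdot(s/\Sigma)$, we deduce that $\tau_n(s)\to0$ whenever $s$ vanishes near the diagonal.

Now take $s=\chi(x)(\xi^1_\alpha\xi^2_\beta-\xi^1_\beta\xi^2_\alpha)\xi^3_\gamma$, which vanishes on the diagonal. We have just seen that $\tau_n(s(1-e_\delta))\to0$. On the other hand $|\tau_n(se_\delta)|\leq C\delta^{1/2}$, by \eqref{eq:m} and Lemma \ref{le:sector}. Hence $\tau_n(s)\to0$, which is the symmetry in $\alpha,\beta$. The other transpositions are identical.
\end{proof}

The same argument applies when one wave meets a family of particles. In the next statement the variable of $\mu_n$ is called $\zeta$.

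\begin{proposition}[A wave and particles]
\label{prop:particle}
Let $\mu_n$ be kinetic measures on an open set $U$, concentrated on $\{p_n=0\}$, with densities bounded in $L^{3/2}_\loc$, and satisfying \eqref{eq:vlasov} for $g_n$. Let $\phi$ be a wave, and let $a(x,\zeta)$ be smooth and $1$-homogeneous with $x$-support compact in $U$. Then
\[
\mu_n\big(a\,(\zeta_\alpha\p_\beta\phi'-\zeta_\beta\p_\alpha\phi')\big)\to0.
\]
By density, the same holds if $a$ is merely continuous.
\end{proposition}

\begin{proof}
For symbols $s(x,\zeta,\xi)$ which are $2$-homogeneous in $\zeta$ and $1$-homogeneous in $\xi$, write $s=m^\gamma\xi_\gamma$ and put $\tau_n(s):=\mu_n\big(m^\gamma(x,\zeta,D)\p_\gamma\phi'\big)$. As before, limits can be computed term by term.

If $s$ is a multiple of $\la\zeta,\zeta\ra$, then $\tau_n(s)\to0$ because $g_n\to g$ uniformly. If it is a multiple of $\la\xi,\xi\ra$, the same follows from \eqref{eq:null}. For multiples of $\la\zeta,\xi\ra$, let $\tilde a$ be any smooth test function for \eqref{eq:vlasov}, and test that equation with $\tilde a\,B\phi'$. This gives
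\[
2\mu_n\big(\tilde a\,g_n^{\alpha\beta}\zeta_\alpha\p_\beta B\phi'\big)=-\mu_n\big(B\phi'\,\{p_n,\tilde a\}\big)\to0,
\]
since $B\phi'\to0$ locally uniformly. Hence $\tau_n(s)\to0$ whenever $s$ vanishes near the diagonal of $\PP^2$. We may assume that $a$ is a product of a function of $x$ and a function of $\zeta$. We then take $s=a\,(\zeta_\alpha\xi_\beta-\zeta_\beta\xi_\alpha)$, and conclude by the second estimate of Lemma \ref{le:sector}.
\end{proof}

\section{The Einstein--Vlasov system in the limit}
\label{se:proof}

We now prove Theorem \ref{thm:main}. Subsequences are taken without mention. By (iii), $\mu_n$ converges weakly to a kinetic measure $\mmat$, concentrated on $\{p=0\}$ and with density in $L^{3/2}_\loc$.

We work in the charts of Proposition \ref{prop:gauge}. Since $y_n\to y$ in $C^1$, the measure $\mmat$ is also the limit of the $\mu_n$ as read in these charts. Shrinking $U$ and interpolating with $\eta$ outside it, we are in the setting of Section \ref{se:waves}. By \eqref{eq:gauge} and the chain rule, any smooth function of the components of $g_n$ becomes a wave after multiplication by a cutoff in $C_c^\infty(U)$. This applies in particular to $g_n^{ij}$ and $G_n^{\alpha\beta}$. In local statements we leave such cutoffs implicit.

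Put $h^{ij}:=g_n^{ij}-g^{ij}$, and let $\nu$ be the defect measure of these sequences on $U$. Indices are raised and lowered with $g$. For symmetric tensors $z,w$ we set
\[
\bar z:=z-\tfrac12(\tr_gz)\,g,\qquad q(z,w):=z^{ij}\bar w_{ij}=:q_{IJ}z^Iw^J,
\]
where $I,J$ stand for pairs of indices.

By \eqref{eq:gauge}, $\p_\alpha G_n^{\alpha\beta}=\rho_nH_n^\beta$ is bounded in $W^{1,3/2}_\loc$. Lemma \ref{le:strong} then gives the first of the following limits, and the second is equivalent to it by the chain rule:
\begin{equation}
\label{eq:wavegauge}
\p_\alpha G'^{\alpha\beta}\to0,\qquad\p_ih^{ij}-\tfrac12g^{ij}g_{\alpha\beta}\p_ih^{\alpha\beta}\to0\qquad\text{in }L^3_\loc(U).
\end{equation}
Consequently, for almost every $(x,\xi)$ and every polarization $z$ of $\nu$,
\begin{equation}
\label{eq:pol}
\la\xi,\xi\ra=0,\qquad\xi_i\bar z^{ij}=0.
\end{equation}
We define
\[
\mgw(s):=\tfrac14\,\nu^{IJ}(\rho\,q_{IJ}\,s),\qquad\mu:=\mmat+\mgw.
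\]

\begin{proposition}[The Einstein equation]
\label{prop:einstein}
$\mgw$ is a kinetic measure concentrated on $\{p=0\}$, with density in $L^{3/2}_\loc$, and $(g,\mu)$ satisfies \eqref{eq:einstein} on $U$.
\end{proposition}

\begin{proof}
Only positivity and \eqref{eq:einstein} need a proof. Take a null frame $\ell=\xi^\sharp,\underline\ell,e_1,\ldots,e_{d-2}$, with $\la\ell,\underline\ell\ra=-1$. By \eqref{eq:pol},
\[
z(\ell,\ell)=z(\ell,e_A)=0,\qquad z(\ell,\underline\ell)=-\tfrac12\tr_gz.
\]
Hence $q(z,z)=\sum_{A,A'}z(e_A,e_{A'})^2\geq0$.

Next, up to errors which tend to $0$ in $L^3_\loc$, we have $\Gamma_n=\Gamma+\dot\Gamma$. Here $\dot\Gamma$ is linear in $\p h$, with continuous coefficients and with symbol
\begin{equation}
\label{eq:gammadot}
\dot\Gamma^i_{\alpha\beta}=-\tfrac12\big(\xi_\alpha z^i_\beta+\xi_\beta z^i_\alpha-\xi^iz_{\alpha\beta}\big).
\end{equation}
Put $t:=\tr_gz$. Using $\la\xi,\xi\ra=0$ and $\xi^\alpha z_\alpha^i=\frac12t\,\xi^i$, we find
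\[
4\la\dot\Gamma^i,\dot\Gamma^j\ra=\big(\tfrac12t^2-t^2+z_{\alpha\beta}z^{\alpha\beta}\big)\xi^i\xi^j=q(z,z)\,\xi^i\xi^j.
\]
Now let $n\to\infty$ in \eqref{eq:bochner} for $g_n$. The terms with $P$ and $H$ converge to those of $g$. The quadratic term has the additional contribution just computed. Comparing with \eqref{eq:bochner} for $g$ we obtain $\Ric(f\nabla x^i,\nabla x^j)=\mu(f\xi^i\xi^j)$, which implies \eqref{eq:einstein}.
\end{proof}

\begin{proposition}[Transport]
\label{prop:transport}
Both $\mmat$ and $\mgw$ satisfy \eqref{eq:vlasov} on $U$.
\end{proposition}

\begin{proof}
\emph{Step 1: the matter.} On the support of $\mu_n$ we have $\{p_n,a\}=\rho_n^{-1}\{\rho_np_n,a\}$. The only term of $\mu_n(\{p_n,a\})$ whose limit is not clear is thus
\[
\mu_n\big(\rho^{-1}\,\p_\lambda G'^{\alpha\beta}\,\zeta_\alpha\zeta_\beta\,\p_{\zeta_\lambda}a\big).
\]
By Proposition \ref{prop:particle} we may replace $\zeta_\alpha\p_\lambda$ with $\zeta_\lambda\p_\alpha$. This term then tends to $0$ by \eqref{eq:wavegauge}. Hence $\mmat(\{p,a\})=0$.

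\medskip
\emph{Step 2: an identity for $\nu$.} By expansion in spherical harmonics it suffices to consider $a=\chi(x)\xi_\gamma b(\xi)$, with $\chi\in C_c^\infty(U)$. Let $\phi_n^I$ be the components $g_n^{ij}$ multiplied by a cutoff which is equal to $1$ near the support of $\chi$. Put $F_n^I:=P_n\phi_n^I$ and $\theta_{IJ}:=\chi q_{IJ}$. We claim that
\begin{equation}
\label{eq:prop}
-\nu^{IJ}\big(\{\rho p,\,q_{IJ}a\}\big)=2\lim_n\int\theta_{IJ}\,F_n^I\,\p_\gamma B\phi'^J.
\end{equation}

To prove it, write \eqref{eq:energy} for $g_n$ with $u=\phi_n^J$, $w=B\phi^I_n$ and $\theta=\theta_{IJ}$, and sum over $I,J$. Express $P_nB\phi^I_n$ through \eqref{eq:comm}. Subtract the same identity for $g$ and the limits $\phi^I$, and let $n\to\infty$.

Undifferentiated factors $G_n$ may be replaced by $G$. We expand every factor $\p\phi_n$ and $\p G_n$ into its limit plus its primed part; terms with only one primed factor disappear. By (B), multipliers commute with $\theta_{IJ}$ on primed factors, up to errors tending to $0$ in $L^3$. By (B) again, every term containing a primed $\phi$ is localized in a compact subset of $U$.

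We first show that the terms containing $\p G'$ give no contribution. Let $u,w$ be waves. By \eqref{eq:defect}, Proposition \ref{prop:three} and \eqref{eq:wavegauge},
\begin{equation}
\label{eq:rule}
\p_\lambda G'^{\alpha\beta}\,\p_\beta u'\rightharpoonup0\ \text{ in }L^{3/2}_\loc(U),\qquad\p_\lambda G'^{\alpha\beta}\,\p_\beta u'\,\p_\gamma w'\ \text{ is negligible in }U.
\end{equation}
Indeed, in both cases the derivatives $\p_\lambda$ and $\p_\beta$ can be exchanged. After expanding $c^\lambda_\alpha$ in spherical harmonics, \eqref{eq:wavegauge} and \eqref{eq:rule} dispose of all the terms with $\p G'$ except
\[
\int\p_\lambda G'^{\alpha\beta}\,c^\lambda_\alpha[\theta_{IJ}\p_\gamma\phi'^J,\p_\beta\phi^I].
\]
Its limit is given by the joint defect measure of $G'^{\alpha\beta}$ and $\phi'^J$. By the first identity in \eqref{eq:c}, the relevant symbol is $\theta_{IJ}\,\xi_\gamma\,\xi_\alpha b(\xi)\,\p_\beta\phi^I$. So $\xi_\alpha$ is contracted with the polarization of $G'^{\alpha\beta}$, and the limit vanishes by \eqref{eq:wavegauge}.

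The remaining terms are computed by \eqref{eq:defect}. Since $p=0$ on the support of $\nu$, the left hand side of \eqref{eq:energy} gives
\[
\nu^{IJ}\big(-2\,\xi_\gamma b\,G^{\alpha\beta}\xi_\beta\,\p_\alpha\theta_{IJ}+\theta_{IJ}\,b\,\p_\gamma G^{\alpha\beta}\xi_\alpha\xi_\beta\big).
\]
By the last identity in \eqref{eq:c}, the two terms of \eqref{eq:comm} together give
\[
-\nu^{IJ}\big(\theta_{IJ}\,\xi_\gamma\,\p_\lambda G^{\alpha\beta}\xi_\alpha\xi_\beta\,\p_{\xi_\lambda}b\big).
\]
The two terms with $F_n$ give the right hand side of \eqref{eq:prop}, because $B$ and $\theta_{IJ}$ are symmetric. Collecting these contributions we get \eqref{eq:prop}.

\medskip
\emph{Step 3: the source.} Put $W_{\gamma,ij}:=q_{ij,J}\,\p_\gamma B\phi'^J$. By (B) and \eqref{eq:wavegauge},
\begin{equation}
\label{eq:W}
g^{\lambda i}W_{\lambda,ij}\to0\qquad\text{in $L^3$ near the support of }\chi.
\end{equation}
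We insert \eqref{eq:bochner} in $\int\chi F_n^{ij}W_{\gamma,ij}$ and examine each term.

For the terms with $H_n$, note that for $f\in C_c^\infty(U)$ and any wave $u$
\[
\int f\,(\p_\lambda H_n\,\p_\gamma u'-\p_\gamma H_n\,\p_\lambda u')=\int u'\,(\p_\gamma H_n\,\p_\lambda f-\p_\lambda H_n\,\p_\gamma f)\to0.
\]
By \eqref{eq:gauge} the convergence extends to $f\in C_c(U)$. We may therefore replace $G_n^{i\lambda}\p_\lambda H_n^j\,W_{\gamma,ij}$ with $G^{i\lambda}\p_\gamma H_n^j\,W_{\lambda,ij}$, which is negligible by \eqref{eq:gauge} and \eqref{eq:W}.

The term with $T_n$ is $2\mu_n(\chi\,\zeta^i\zeta^jW_{\gamma,ij})+o(1)$. By Proposition \ref{prop:particle} we may replace $\zeta^iW_{\gamma,ij}$ with $\zeta_\gamma g^{\lambda i}W_{\lambda,ij}$. This term thus tends to $0$ by \eqref{eq:W}.

It remains to consider $2\rho\la\Gamma^i+\dot\Gamma^i,\Gamma^j+\dot\Gamma^j\ra W_{\gamma,ij}$. The part without $\dot\Gamma$ is negligible by weak convergence.

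The part $\la\dot\Gamma^i,\dot\Gamma^j\ra W_{\gamma,ij}$ is a product of three waves. By Proposition \ref{prop:three} we may compute as if the three derivatives were the same covector $\xi$. By Lemma \ref{le:Q0} and \eqref{eq:wavegauge} we may moreover use \eqref{eq:pol} for each of the three polarizations $z_1,z_2,z_3$. Expand the product by \eqref{eq:gammadot}. Every term which contains neither $\la\xi,\xi\ra$ nor $\xi^i\bar z_{3,ij}$ is a multiple of
\[
\xi_\gamma\,(\xi^\beta z_{1,\beta}^{\,i})\,(\xi^\alpha z_{2,\alpha}^{\,j})\,\bar z_{3,ij}.
\]
Replacing $\xi^\beta z_{1,\beta}^{\,i}$ with $\frac12(\tr_gz_1)\xi^i$ produces the factor $\xi^i\bar z_{3,ij}$ here too. So this part is negligible.

Finally, the part linear in $\dot\Gamma$ converges to the integral against $\nu$ of the quadratic form $4\rho a\la\Gamma^i,\dot\Gamma^j\ra\bar z_{ij}$. The tensor $S^{i\beta}:=z^{\beta j}\bar z^{\,i}_j$ is symmetric. Hence, by \eqref{eq:pol} and \eqref{eq:gammadot},
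\[
4\la\Gamma^i,\dot\Gamma^j\ra\bar z_{ij}=-4\,\xi^\alpha g_{i\lambda}\Gamma^\lambda_{\alpha\beta}S^{i\beta}=-2\,\xi^\alpha\p_\alpha g_{i\beta}\,S^{i\beta}=-\xi^\alpha\p_\alpha q_{IJ}\,z^Iz^J.
\]

We have shown that the right hand side of \eqref{eq:prop} equals $-2\nu^{IJ}(\rho a\,\xi^\alpha\p_\alpha q_{IJ})$. On $\{p=0\}$ we have
\[
\{\rho p,\,q_{IJ}a\}=\rho\,q_{IJ}\{p,a\}+2\rho a\,\xi^\alpha\p_\alpha q_{IJ}.
\]
Therefore \eqref{eq:prop} reduces to $\mgw(\{p,a\})=0$.
\end{proof}

It remains to see that the measures built in different charts agree. Our charts depend on $n$, so we need a stable version of the usual transformation rule for defect measures.

\begin{lemma}
\label{le:change}
Let $\psi_n$ be diffeomorphisms of a ball onto open sets, converging in $C^1$ to a diffeomorphism $\psi$. Let $u_n^I\rightharpoonup0$ in $W^{1,3}$ have defect measure $\hat\nu$. Then the defect measure $\nu$ of $u^I_n\circ\psi_n$, multiplied by $|\det\d\psi|$, is the pull-back of $\hat\nu$ under the map induced by $\psi$ on covectors.
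\end{lemma}

\begin{proof}
If $\psi_n$ is a fixed affine map, this is a change of variables in \eqref{eq:defect}.

Next let $\Psi$ be a diffeomorphism of $\R^d$ with $|\d\Psi-I|\leq\varepsilon$, and put $Ku:=u\circ\Psi$. On $L^2$ vector fields, both the pull-back of one-forms and the Piola transformation differ from $K$ by $O(\varepsilon)$ in norm. The first preserves gradients. The second preserves their orthogonal complement, the divergence free fields. Hence $K$ commutes up to $O(\varepsilon)$ with the orthogonal projection $(R_{\alpha\beta})$ onto gradients. The symbols of the $R_{\alpha\beta}$ generate a dense subalgebra of $C(\PP)$. So for each $b$ we have $\|[K,B]\|_{L^2\to L^2}\to0$ as $\varepsilon\to0$, uniformly in $\Psi$. The convergence is also uniform on compact families of $b$.

Given $\varepsilon$, cover the support of a test symbol by small balls. On each of them, for $n$ large, $\psi_n$ is a fixed affine map composed with the restriction of some $\Psi$ as above. Choose a partition of unity $\sum\chi_j^2=1$ subordinate to this cover, and apply \eqref{eq:defect} to the functions $\chi_j\,(u_n^I\circ\psi_n)$. On the symbol multiplied by $\chi_j^2$, the two measures in the statement differ by at most $o(1)\,\tr\nu(\chi_j^2|\xi|^2)$, where $o(1)\to0$ as $\varepsilon\to0$ uniformly in $j$. Sum over $j$ and let $\varepsilon\to0$.
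\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cover $M$ by countably many neighborhoods as in Proposition \ref{prop:gauge}, and take a diagonal subsequence. By Propositions \ref{prop:einstein} and \ref{prop:transport}, $(g,\mmat+\mgw)$ is a weak solution in each of them. We only need to check that $\mgw$ does not depend on the neighborhood.

Consider two overlapping ones, and mark the objects of the second with a hat. The transition maps $\psi_n$ are bounded in $W^{2,3}$ and converge in $C^1$ to a map $\psi$. We have
\[
\hat g_n^{-1}\circ\psi_n=\d\psi_n\,g_n^{-1}\,\d\psi_n^T,
\]
while $\hat g^{-1}\circ\psi_n\to\hat g^{-1}\circ\psi$ strongly in $W^{1,3}_\loc$. Differentiate this identity and consider the joint defect measure of $h$, $\hat h\circ\psi_n$ and $\d\psi_n-\d\psi$. Let $z$ and $\hat z$ be the first two components of a polarization. The last sequence is curl free, so the third component is the tensor product of a vector with $\xi$. It follows that, for some vector $Z$,
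\[
(\d\psi)^{-1}\,\hat z\,(\d\psi)^{-T}=z+\xi^\sharp\otimes Z+Z\otimes\xi^\sharp.
\]
Therefore
\[
\hat q(\hat z,\hat z)=q(z,z)+4\,\xi_i\bar z^{ij}Z_j+2\la\xi,\xi\ra\la Z,Z\ra.
\]
On $\{p=0\}$ the last two terms vanish by \eqref{eq:pol}. Off this set $z=0$, and $\hat z=0$ as well by Lemma \ref{le:change}. So $\hat q(\hat z,\hat z)=q(z,z)$ almost everywhere. Since $\rho=(\hat\rho\circ\psi)\,|\det\d\psi|$, Lemma \ref{le:change} shows that the two definitions of $\mgw$ coincide.
\end{proof}

\begin{remark}
The exponent $3$ is the one for which the transport equation has a direct meaning. Indeed, if $\p g_n$ is bounded in $L^r$, then the density of $\mgw$ lies in $L^{r/2}$ and the force in \eqref{eq:vlasov} lies in $L^r$. Their product is integrable in general only for $r\geq3$. The H\"older bound in (ii) serves to keep multipliers of order zero under uniform control; it is automatic when $r>d$.
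\end{remark}

\begin{remark}
We do not treat sequences which are only bounded in $W^{1,2}$. For these the energy may concentrate, as happens for the null dust shells of \cite{LR}. Nor do we address the converse question raised in \cite{Burnett}, namely which solutions of \eqref{eq:EV} are limits of vacuum metrics; see \cite{HL3} for results in that direction.
\end{remark}

\end{document}
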